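\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,mathtools,amssymb,enumitem}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\RE}{Re}
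\DeclareMathOperator{\IM}{Im}
\setlist[enumerate]{label=\textnormal{(\roman*)},leftmargin=2em,itemsep=3pt}

\title[Equilibria of any Seifert pressure topology]{Magnetohydrostatic equilibria\\ of any Seifert pressure topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider a solid torus in $\R^3$ with a Seifert fibration, and a function that is constant on the fibers and on the boundary and has nondegenerate critical fibers in the interior. We prove that, after an isotopy, this function is the pressure of a real-analytic magnetohydrostatic equilibrium whose magnetic lines are the fibers. The knot type, the number of magnetic axes and the pattern of islands and separatrices are arbitrary. The equilibria have no Euclidean symmetries, and each is the unique global minimizer of the magnetic energy in its topological class. This classifies the Morse--Bott pressures of equilibria with closed field lines in a solid torus. The current can be prescribed up to a small error, and an analogous result holds for the proportionality factor of a force-free field. The main tool is a control argument in which rapidly oscillating harmonic deformations of a thin tube shape the period function of the magnetic lines.
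\end{abstract}
\maketitle

\section{Introduction}

Arnold's structure theorem~\cite{Arnold65} shows that the regular pressure surfaces of a confined plasma in equilibrium are invariant tori. It does not say how the families of tori can be assembled along the critical levels, that is, which configurations of magnetic axes, islands and separatrices occur. If the Riemannian metric may be chosen together with the solution, this question was answered by Cardona~\cite{Cardona}, who realized every admissible Morse--Bott function. For the Euclidean metric, Grad's conjecture~\cite{Grad,CDG} predicted that even the simplest configuration, a single family of nested tori, requires a symmetry.

The first smooth toroidal equilibria without a continuous symmetry are due to Lortz~\cite{Lortz}. A reflection forces their magnetic lines to close, and the pressure is a function of the period of these lines. As Drivas, Elgindi and Ginsberg observe~\cite{DEG}, that construction gives no control of the topology of the pressure levels. They obtained nested levels in a periodic cylinder.

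Grad's conjecture has now been disproved, by G\'omez-Serrano, Liehr and Taylor~\cite{GSLT} and by Landreman~\cite{Landreman}, whose explicit solutions were extended in~\cite{ICLT,IJLCT}. De Lacy and Sato~\cite{LS} found an analytic example with trivial symmetry group. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas~\cite{EPP} then constructed smooth examples of every knot type, by deforming covers of the axisymmetric Seifert equilibria of~\cite{PSS}. In all these examples the pressure has a single critical curve, surrounded by nested tori.

In this article we prescribe the whole pressure function, up to isotopy, and not only the knot type of one axis. We also show that the resulting equilibria solve the variational problem of Arnold and Moffatt~\cite{Arnold74,Moffatt}, in which the magnetic energy is minimized among fields with a given topology.

A magnetohydrostatic equilibrium in a bounded domain $\Omega\subset\R^3$ is a pair $(B,P)$ such that
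\begin{equation}\label{MHS}
\Div B=0,\qquad (\curl B)\times B=\nabla P\quad\text{in }\Omega,\qquad B\cdot n=0\quad\text{on }\partial\Omega .
\end{equation}
Equivalently, $B$ is a steady Euler flow with Bernoulli function $-P$.

To describe the topologies, we identify $\R^2$ with $\C$, let $D_r$ be the closed disk of radius $r$, and write $D=D_1$ and $\T=\R/2\pi\Z$. Given coprime integers $a$ and $q\ge1$, set
\[
R=e^{2\pi\ii a/q},\qquad \sigma(y,s)=(R^{-1}y,\,s+2\pi/q),\qquad M=(D\times\T)/\sigma .
\]
The curves $y=\mathrm{const}$ are the \emph{fibers} of the solid torus $M$. Every effective circle action without fixed points on an oriented solid torus is conjugate to translation in $s$ on one of these models, by an orientation-preserving diffeomorphism~\cite{Seifert}. Functions on $M$ that are constant on the fibers are the same as $R$-invariant functions on $D$.

We call a smooth $R$-invariant function $h$ on $D$ \emph{admissible} if it is constant on $\partial D$, has no critical points on $\partial D$, and all its critical points have finite multiplicity. The last condition means that, for some integer $\mu$, every germ vanishing to order $\mu$ at a critical point lies in the ideal generated by $\partial_1h$ and $\partial_2h$. Nondegenerate critical points satisfy it with $\mu=1$.

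\begin{theorem}\label{T.main}
Let $\Phi_0:M\to\R^3$ be a smooth orientation-preserving embedding and let $h$ be admissible. There are an embedding $\Phi$ isotopic to $\Phi_0$ and an equilibrium $(B,P)$ on the interior $\Omega$ of $\Phi(M)$, real analytic in a neighborhood of $\overline\Omega$ and with $B$ nowhere zero, such that:
\begin{enumerate}
\item $P\circ\Phi=h$, and $\Phi$ maps the fibers onto the magnetic lines.
\item If $\Psi$ is any volume-preserving diffeomorphism of $\overline\Omega$ isotopic to the identity, then $B'=\Psi_*B$ satisfies
\begin{equation}\label{energy}
\int_\Omega|B'|^2-\int_\Omega|B|^2\ge\frac12\int_\Omega|B'-B|^2 .
\end{equation}
\item The identity is the only Euclidean isometry that preserves $\Omega$.
\end{enumerate}
\end{theorem}

The knot type and the framing of $\Phi_0$ are arbitrary, and so is the arrangement of the maxima, minima and saddles of $h$. For instance, if $q$ maxima and $q$ saddles alternate along a circle, we obtain a chain of pressure islands whose axis is a cable of the prescribed knot. The islands may contain further islands to any finite depth, and the separatrices may join any number of saddles. Restricting to a region between regular levels gives equilibria in domains with several boundary tori.

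Inequality~\eqref{energy} says that $B$ is the unique ground state of its topological class. In particular, this class has a ground state without current sheets, however many separatrices there are. The inequality also gives nonlinear stability. In a smooth solution of the incompressible nonresistive MHD equations the field is transported by the flow and the total energy does not increase. Hence, if the initial field lies in this class, $\norm{u(t)}_{L^2}^2+\frac12\norm{B(t)-B}_{L^2}^2$ is bounded by the initial excess of energy.

The hypothesis that $h$ be constant on the fibers of a Seifert fibration is also necessary for equilibria with closed lines, so we obtain a classification.

\begin{corollary}\label{C.class}
Let $V\subset\R^3$ be a smooth solid torus. Let $h\in C^\infty(V)$ be constant on $\partial V$, and suppose that its critical set consists of finitely many interior closed curves with nondegenerate normal Hessian. The following are equivalent:
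\begin{enumerate}
\item An isotopy of $\R^3$ takes $h$ to the pressure of a smooth equilibrium whose field has no zeros and only closed lines.
\item The function $h$ is invariant under a circle action on $V$ without fixed points.
\end{enumerate}
\end{corollary}

Although the magnetic lines are closed, the current lines (the vortex lines of the Euler flow) can have rich dynamics. We write $\nabla^\perp=(-\partial_2,\partial_1)$.

\begin{theorem}\label{T.current}
Let $\lambda$ be a smooth $R$-invariant function on $D$, and let $k\ge1$ and $\nu>0$. The equilibrium in Theorem~\ref{T.main} can be chosen so that a positive constant multiple of $\Phi^*(\curl B)$ is within $\nu$ of $\lambda\,\partial_s+\nabla^\perp h$ in $C^k(M)$.
\end{theorem}

With $\lambda=1$, the model field is the suspension of the Hamiltonian flow of $h$. The nondegenerate saddles of $h$ then become hyperbolic closed vortex lines, whose invariant manifolds lie exactly on the prescribed critical levels. In Section~\ref{S.ff} we prove a parallel statement for force-free fields: every admissible function is, up to isotopy, the proportionality factor of an analytic Beltrami field.

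\begin{remark}
We do not obtain magnetic shear. The existence of $C^\infty$ knotted equilibria with nonconstant rotational transform, left open in~\cite{EPP}, is not settled here. Nor do we treat the irrational slopes of that paper, or Morse--Bott functions that are not invariant under a circle action. The domain is a thin tube selected by the construction, and the variation of the pressure is small compared with $|B|^2$.
\end{remark}

Section~\ref{S.ideas} outlines the argument. In Section~\ref{S.curve} we choose the curve around which the tube is built. The equations are derived in Section~\ref{S.nonlinear}, and their linearization is inverted in Section~\ref{S.inverse}. Section~\ref{S.control} contains the control argument. The results stated above are proved in Section~\ref{S.proof}, and force-free fields are considered in Section~\ref{S.ff}.

\section{Ideas of the proof}\label{S.ideas}

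\noindent\emph{Closed lines as unknowns.} We work in a tube of radius $\eps$ around a closed curve $\gamma$ with curvature vector $\kappa$. The unknown is the rescaled transverse position $X(y,s)$ of the magnetic line with label $y$. It is periodic in the arclength $s$, so the lines close without any help from a symmetry. Following Lortz~\cite{Lortz}, we take the pressure to be a function of the period $\oint dl/|B|$. To first order in $\eps$ this period is $2\pi(1+\eps w)$, where
\begin{equation}\label{heur}
w(y)=-\frac1\pi\int_0^{2\pi}\kappa(s)\cdot X(y,s)\,ds .
\end{equation}
As in reduced magnetohydrodynamics~\cite{Strauss}, the limit $\eps=0$ is the planar Euler equation for the flow $X$, with $s$ as time. We therefore need a time-periodic planar flow for which~\eqref{heur} is a prescribed function.

\medskip\noindent\emph{The linearized problem.} We write the equations as a first-order system for the velocity $\partial_sX$. This avoids any loss of derivatives, for the same reason as in the work of Ebin and Marsden~\cite{EM}. We solve the system in a majorant algebra of the kind used for Goursat problems~\cite{Wagschal}, where integration in $z=y_1+\ii y_2$ or in $\bar z$ gains a derivative in every direction, including $s$. The thin-tube limit is then a regular perturbation, and the ordinary implicit function theorem applies. The kernel of the linearization consists of gradients of harmonic functions of $y$. Field-line coordinates and harmonic free data also underlie the convergent expansion about a circle in~\cite{LS}.

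\medskip\noindent\emph{Shaping the pressure.} At first order, the kernel can only produce harmonic functions $w$, which have no extrema. We choose the first-order displacement so that it does not contribute to~\eqref{heur}, and use its quadratic effect. A displacement $\xi=\bar f$, with $f$ holomorphic in $z$, feeds the term $2\IM(\overline{f_z}\,\partial_sf_z)$ into the vorticity equation. If $f$ oscillates rapidly in $s$, this term converges weakly to a signed sum of squared moduli of holomorphic polynomials. Every real polynomial is such a sum. Thus the vorticity equation no longer restricts the second-order displacement, and we can approximate any pressure and any parallel current. This step is modeled on Nash's use of fast oscillations~\cite{Nash}. Harmonic controls for planar Lagrangian flows were used by Glass and Horsin~\cite{GH}.

\medskip\noindent\emph{From approximation to realization.} A fixed-point argument matches finitely many jets of the pressure at the critical points of $h$. Finite determinacy~\cite{Tougeron} then turns the approximation into the identity $P\circ\Phi=h$. Finally, we make the pressure an increasing function of the period, which is the favorable sign in the interchange criterion~\cite{RL}. An energy--Casimir identity and a planar isoperimetric inequality then yield~\eqref{energy}.

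\section{The reference curve and the adapted coordinates}\label{S.curve}

We work on the cover $\R^2\times\T$. A function or a differential form is \emph{invariant} if it is fixed by $\sigma^*$, and a $\C$-valued function $X$ is \emph{equivariant} if $X\circ\sigma=R^{-1}X$. We denote by $\av f$ the mean of $f$ over $s\in\T$, set $\widetilde f=f-\av f$, and let $\partial_s^{-1}f$ be the primitive of $\widetilde f$ with zero mean. These operations act on forms coefficient by coefficient. A dot denotes the Euclidean product in $\C=\R^2$. For a planar field $\xi$, divergence and curl are taken in $y$, so that
\begin{equation}\label{dz}
2\partial_z\xi=\Div\xi+\ii\curl\xi,\qquad z=y_1+\ii y_2 .
\end{equation}

We shall use twice that \emph{a compact set with trivial Euclidean symmetry group keeps this property under small perturbations in the Hausdorff distance}. Indeed, a nontrivial symmetry of a compact set is not a translation, so one of its powers has a linear part at distance at least $1$ from the identity. If such symmetries existed along a convergent sequence of sets, a subsequence would converge to a nontrivial symmetry of the limit.

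Let $\ell=2\pi/q$. A \emph{framed curve} is an embedded closed curve $\gamma$ of period $\ell$ with a smooth family of positively oriented isometries $\mathbf e(s):\C\to\gamma'(s)^\perp$ such that $\mathbf e(s+\ell)=\mathbf e(s)R$. An orientation-preserving embedding of $M$ has a framed core, obtained by projecting its derivative in $y$ at $y=0$ to the normal plane and taking the orthogonal polar factor. By the uniqueness of tubular neighborhoods, embeddings with isotopic framed cores are isotopic.

\begin{lemma}\label{L.curve}
The framed core of $\Phi_0$ is isotopic to a real-analytic framed curve $(\gamma,\mathbf n)$, parametrized by arclength, such that the image of $\gamma$ has no Euclidean symmetries and
\begin{equation}\label{bishop}
\gamma''=\mathbf n\kappa,\qquad \mathbf n'x=-(\kappa\cdot x)\gamma'\quad(x\in\C),\qquad \av\kappa=0 .
\end{equation}
The function $\kappa:\T\to\C$ is analytic, equivariant and not identically zero.
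\end{lemma}

\begin{proof}
Given a framed curve $(\gamma,\mathbf e)$, let $\mathbf n=\mathbf e\,e^{\ii\phi}$ be the parallel frame~\cite{Bishop} with $\phi(0)=0$, and let $\kappa$ be the curvature vector in this frame. Set $\Theta=\phi(\ell)$, and let $K\in\C$ be the integral of $\kappa$ with respect to arclength over one period. Both quantities are invariant under dilations. If $\Theta=0$, then $\mathbf n$ is a framing homotopic to $\mathbf e$, and $\kappa(s+\ell)=R^{-1}\kappa(s)$. It therefore suffices to find an analytic curve without symmetries for which $\Theta=0$ and $K=0$, and to dilate it to length $\ell$.

Start from a smooth representative that has no symmetries and whose period ends with a straight segment. We shall replace short pieces of this segment by \emph{coils}. A coil of angle $\alpha\in(0,\pi/2)$ is a graph $(x(u),u)\in\C\times\R$ over the segment, with
\[
x'(u)=\tan\alpha\;\beta(u)e^{\ii\varphi(u)} .
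\]
Here $\beta$ rises from $0$ to $1$, stays equal to $1$ and returns to $0$, while $\varphi$ goes from $0$ to $2\pi$ within the interval where $\beta=1$. We require $\int\beta e^{\ii\varphi}\,du=0$, so that the coil returns to the segment. This is achieved by a symmetric profile in which $\varphi$ stays at $\pi$ for a suitable time. Coils can be scaled to be arbitrarily small. They then change neither the isotopy class nor the absence of symmetries.

The unit tangent of a coil leaves the pole of the sphere along a meridian, goes once around the parallel of colatitude $\alpha$, and comes back. By the Gauss--Bonnet theorem, a coil and its mirror image change $\Theta$ by $\pm2\pi(1-\cos\alpha)$. The contribution of the coil to $K$ is the displacement of the planar development of this spherical loop. The development consists of a circular arc of radius $\tan\alpha$ and angle $2\pi\cos\alpha$, and two radial segments of length $\alpha$. Hence this contribution has modulus
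\[
k(\alpha)=2(\tan\alpha-\alpha)\sin(\pi\cos\alpha)>0 .
\]
Rotating the coil about the segment by an angle $\psi$ multiplies the contribution by $e^{\ii\psi}$ and does not affect $\Theta$.

Inserting one coil if necessary, assume that $\Theta\ne0$. We first insert enough coils of the appropriate handedness, with a common angle $\alpha$, to make $\Theta=0$. At this value of $\alpha$ we have $\partial_\alpha\Theta\neq0$. Let $K_0$ be the resulting value of $K$. After these coils we insert $2m$ more, of angle $\pi/4$, half of each handedness, rotated by angles $\psi_1,\dots,\psi_{2m}$. They leave $\Theta$ unchanged and add to $K_0$ a total of $2m$ vectors of length $k(\pi/4)$ with arbitrary directions. If $m\ge2$ and $2mk(\pi/4)>|K_0|$, we can make $K=0$ with vectors that are not all parallel. At such parameters the map $(\alpha,\psi)\mapsto(\Theta,K)$ vanishes and has rank three.

Restrict the parameters to a small three-dimensional ball on which this map is a diffeomorphism onto its image. Replace the curves of the family by partial sums of their Fourier series, which converge in $C^2$ uniformly on the ball. Since $(\Theta,K)$ is continuous in the $C^2$ topology, the invariance of the degree gives an analytic curve with $\Theta=0$ and $K=0$. Its arclength parametrization and its parallel frame are analytic, and $\kappa\not\equiv0$ because the curve is closed.
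\end{proof}

We fix this curve from now on. By~\eqref{bishop}, in the tubular coordinates $(x,s)\mapsto\gamma(s)+\eps\,\mathbf n(s)x$ the Euclidean metric is
\begin{equation}\label{metric}
(1-\eps\kappa\cdot x)^2ds^2+\eps^2|dx|^2 .
\end{equation}
For small $\eps>0$, these coordinates embed $(D_4\times\T)/\sigma$, and their restriction to $M$ is isotopic to $\Phi_0$.

\section{The nonlinear problem}\label{S.nonlinear}

The unknown is a pair $u=(U,\varpi)$, where $U$ is an equivariant planar field with $\av U=0$ and $\varpi$ is an invariant real function. We set
\begin{equation}\label{defs}
X=y+\partial_s^{-1}U,\qquad H=1-\eps\kappa\cdot X,\qquad b=\frac{1+\eps^2\varpi}{H^2},\qquad \theta=\varpi\,ds+b\,U\cdot dX .
\end{equation}
Here $dX$ is the full differential in $(y,s)$, and $\partial_sX=U$. The magnetic field will be the image of $b\,\partial_s$ under
\[
\Xi(y,s)=\gamma(s)+\eps\,\mathbf n(s)X(y,s).
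\]
To describe its period, we write $1/b=1+\eps m$ and introduce
\begin{equation}\label{period}
m=\frac{-2\kappa\cdot X+\eps(\kappa\cdot X)^2-\eps\varpi}{1+\eps^2\varpi},\qquad w=\av m,\qquad T=1+\eps w,\qquad \tau=\partial_s^{-1}m .
\end{equation}
On the cover, the line with label $y$ has period $2\pi T(y)$. All the quantities in~\eqref{defs} and~\eqref{period} are regular at $\eps=0$.

Fix $c\in\{0,1\}$. The value $c=0$ is needed only for force-free fields. The equation that we impose is $\cF(u,\eps)=0$, where
\begin{equation}\label{F}
\cF(u,\eps)=\Bigl(\widetilde{d\theta}-c\,\eps\,d\tau\wedge dw,\ \ \partial_s(Hb\det D_yX),\ \ \av{\varpi+b|U|^2}+c\,(w+\tfrac12\eps w^2)\Bigr).
\end{equation}
We also denote by $\Lambda(y)$ the coefficient of $dy_1\wedge dy_2$ in $\av{d\theta}$. It is not prescribed by~\eqref{F}.

\begin{proposition}\label{P.equiv}
Let $u$ be a smooth solution of $\cF(u,\eps)=0$ on $D_3\times\T$. Suppose that $\eps>0$ and $\norm u_{C^1}$ are small. Then $\Xi$ embeds $(D_3\times\T)/\sigma$, and
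\[
B=\Xi_*(b\,\partial_s),\qquad P\circ\Xi=c\,\eps^2w
\]
satisfy $\Div B=0$ and $(\curl B)\times B=\nabla P$. Moreover, $\rho=Hb\det D_yX$ depends only on $y$, and
\begin{align}
\Xi^*(\iota_BdV)&=\eps^2\rho\,dy_1\wedge dy_2,\label{flux}\\
\Xi^*(\iota_{\curl B}dV)&=\eps^2\bigl(\Lambda\,dy_1\wedge dy_2+c\,(T\,ds+\eps\,d\tau)\wedge dw\bigr).\label{current}
\end{align}
\end{proposition}

\begin{proof}
Each map $X(\cdot,s)$ is $C^1$-close to the identity on a convex set, so it is an embedding into $D_4$. Hence $\Xi$ is an embedding of the quotient. By~\eqref{metric},
\[
\Xi^*dV=\eps^2H\det D_yX\,dy_1\wedge dy_2\wedge ds,\qquad \Xi^*B^\flat=bH^2ds+\eps^2b\,U\cdot dX=ds+\eps^2\theta .
\]
The first identity gives~\eqref{flux}. This form is closed by the second equation in~\eqref{F}, so $\Div B=0$.

Since $\theta(\partial_s)=\varpi+b|U|^2$, the third equation gives
\[
\av{d\theta}=d\av\theta=\Lambda\,dy_1\wedge dy_2+c\,T\,ds\wedge dw .
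\]
Adding the first equation, we obtain~\eqref{current}. Finally, $T+\eps\partial_s\tau=1+\eps m=1/b$. Therefore the contraction of~\eqref{current} with $b\,\partial_s$, which is the pullback of $((\curl B)\times B)^\flat$, equals $c\,\eps^2dw$.
\end{proof}

\section{Right inverse of the linear operator}\label{S.inverse}

Fix $r>0$ such that the real and imaginary parts of $\kappa$ are holomorphic in the strip $|\IM s|<2r$. For a power series $f$ in $(z,\bar z)$ with coefficients in $C^\infty(\T)$ and an integer $n\ge0$, put
\[
\norm f_n=\sum_{\alpha\in\mathbb N^3}\frac{(1+|\alpha|)^n\,8^{\alpha_1+\alpha_2}\,r^{\alpha_3}}{|\alpha|!}\,[f]_\alpha,\qquad [f]_\alpha=\sup_{s\in\T}\bigl|\partial_z^{\alpha_1}\partial_{\bar z}^{\alpha_2}\partial_s^{\alpha_3}f(0,s)\bigr| .
\]
Let $\cA^n$ be the Banach space of series for which this norm is finite. We denote by $I_z$ and $I_{\bar z}$ the termwise primitives in $z$ and in $\bar z$ without constant of integration. By a \emph{polynomial} we mean a polynomial in $y$ whose coefficients are periodic and holomorphic in $|\IM s|<2r$. By Cauchy's estimates, polynomials belong to every $\cA^n$.

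\begin{lemma}\label{L.algebra}
Each $\cA^n$ is a Banach algebra. Its elements are real analytic for $|y|<4$, and $\norm f_{C^k(D_3\times\T)}\le C_k\norm f_0$ for every $k$. The following operators are bounded:
\[
\partial_z,\partial_{\bar z},\partial_s:\cA^{n+1}\to\cA^n,\qquad I_z,I_{\bar z}:\cA^n\to\cA^{n+1},\qquad \av{\cdot},\ \partial_s^{-1},\ (\cdot)|_{z=0}:\cA^n\to\cA^n .
\]
\end{lemma}

\begin{proof}
The algebra property follows from the Leibniz rule and the inequalities
\[
\binom\alpha\beta\le\binom{|\alpha|}{|\beta|},\qquad 1+|\alpha|\le(1+|\beta|)(1+|\alpha-\beta|).
\]
The Taylor series of $f$ at $(0,s)$, in the increments $(z,\bar z,t)$, is majorized by
\[
\norm f_0\sum_{j\ge0}\Bigl(\frac{|z|+|\bar z|}8+\frac{|t|}r\Bigr)^j .
\]
This gives the analyticity and the $C^k$ bounds. Increasing one entry of $\alpha$ by one multiplies the weight by a factor comparable to $1/(1+|\alpha|)$, whichever entry is chosen. This proves the assertions about derivatives and about $I_z$ and $I_{\bar z}$. The bounds for the mean and for the restriction to $z=0$ are immediate. Lastly, $[\partial_s^{-1}f]_\alpha\le4\pi[f]_\alpha$ if $\alpha_3=0$, and $[\partial_s^{-1}f]_\alpha\le2[f]_{\alpha-(0,0,1)}$ otherwise.
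\end{proof}

Let $\mathcal X$ be the space of pairs $(U,\varpi)$ as in Section~\ref{S.nonlinear} with components in $\cA^1$. Let $\mathcal Y$ be the space of real invariant triples $(F,f,g)$ of the following kind: $F$ is a closed two-form with coefficients in $\cA^0$ and $\av F=0$; $f\in\cA^0$ has $\av f=0$; and $g\in\cA^1$ is independent of $s$.

The map $\cF$ is real analytic from a neighborhood of the origin in $\mathcal X\times\R$ to $\mathcal Y$. Indeed, $X$, $H$, $b$, $w$ and $\tau$ are analytic functions of $(u,\eps)$ with values in $\cA^1$. The expressions
\[
d\theta=d\varpi\wedge ds+\sum_id(bU_i)\wedge dX_i,\qquad d\tau\wedge dw,\qquad \partial_sD_yX=D_yU
\]
involve only first derivatives of functions in $\cA^1$. Also, $d\tau\wedge dw$ is closed and has zero mean.

At $\eps=0$ we have $H=b=1$ and $w=-2\av{\kappa\cdot X}$. Since $\av\kappa=0$, it follows that $\cF(0,0)=0$. The linearization $L=D_u\cF(0,0)$ is
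\begin{equation}\label{L}
L(U,\varpi)=\Bigl(d(\widetilde\varpi\,ds+U\cdot dy),\ \ \Div U,\ \ \av\varpi-2c\av{\kappa\cdot\partial_s^{-1}U}\Bigr).
\end{equation}

\begin{proposition}\label{P.inverse}
The operator $L:\mathcal X\to\mathcal Y$ has a bounded right inverse $\mathcal R$.
\end{proposition}

\begin{proof}
Let $(F,f,g)\in\mathcal Y$ and write $F=F_1\,dz\wedge d\bar z+F_2\,dz\wedge ds+F_3\,d\bar z\wedge ds$. As $F$ is closed, $\partial_zF_3=\partial_{\bar z}F_2-\partial_sF_1$. Using this relation, one checks that the one-form
\[
(I_zF_1)\,d\bar z+\bigl(I_zF_2+I_{\bar z}(F_3|_{z=0})\bigr)\,ds
\]
has differential $F$. Its coefficients lie in $\cA^1$ and have zero mean. Taking its real part and averaging over the powers of $\sigma$, we obtain a real invariant primitive $\beta\cdot dy+\beta_0\,ds$ of $F$ with the same properties.

The function $\phi=\frac14I_zI_{\bar z}(f-\Div\beta)$ is real and invariant, belongs to $\cA^2$, has zero mean and satisfies $\Delta_y\phi=f-\Div\beta$. Then $U=\beta+\nabla_y\phi$ and $\widetilde\varpi=\beta_0+\partial_s\phi$ solve the first two equations of $L(U,\varpi)=(F,f,g)$. The third equation determines $\av\varpi$. All these operations are linear and bounded by Lemma~\ref{L.algebra}.
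\end{proof}

\begin{corollary}\label{C.correct}
For $(u,\eps)$ near the origin of $\mathcal X\times\R$ there is $u_*\in\mathcal X$, depending continuously on $(u,\eps)$, such that $\cF(u_*,\eps)=0$ and $\norm{u_*-u}_{\mathcal X}\le C\norm{\cF(u,\eps)}_{\mathcal Y}$.
\end{corollary}

\begin{proof}
The derivative of $e\mapsto e-\cF(u+\mathcal Re,\eps)$ vanishes at $(e,u,\eps)=0$. For small $(u,\eps)$, this map is thus a contraction with constant $1/2$ of a fixed small ball of $\mathcal Y$. Its fixed point depends continuously on $(u,\eps)$ and has norm at most $2\norm{\cF(u,\eps)}_{\mathcal Y}$. Take $u_*=u+\mathcal Re$.
\end{proof}

\section{Shaping the pressure}\label{S.control}

Let $\cP_d$ be the space of real $R$-invariant polynomials of degree at most $d$ that do not depend on $s$. In this section we construct exact solutions for which $w$ and $\Lambda$, after rescaling, approximate any two elements of $\cP_d$. The first step is to solve the equations with $\eps=0$ up to second order in the expansion $X=y+\delta\xi+\delta^2\eta$.

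\begin{lemma}\label{L.control}
Let $\cK\subset\cP_d\times\cP_d$ be compact, and let $k\ge0$ and $\nu>0$. There are equivariant polynomial fields $\xi$ and $\eta$ of zero mean, depending continuously on $(h_0,\lambda_0)\in\cK$ in every $\cA^n$, with the following properties. If $S$ is the coefficient of $dy_1\wedge dy_2$ in $\sum_id(\partial_s\xi_i)\wedge d\xi_i$, then
\begin{gather}
\Div\xi=\curl\xi=0,\qquad\av{\kappa\cdot\xi}=0,\label{order1}\\
\partial_s(\Div\eta+\det D_y\xi)=0,\qquad\partial_s\curl\eta+\widetilde S=0,\label{order2}\\
\norm{-2\av{\kappa\cdot\eta}-h_0}_{C^k(D_3)}+\norm{\av S-\lambda_0}_{C^k(D_3)}<\nu .\label{target}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: the desired displacement.} For a planar polynomial field $G$ independent of $s$, consider
\[
G\longmapsto-2\av{\kappa\cdot\nabla^\perp(\kappa\cdot G)} .
\]
This is a homogeneous first-order operator with constant coefficients. It is not zero, because the matrix $\av{\kappa\otimes\kappa}$ is not zero. Hence it maps the fields of degree at most $d+1$ onto the functions of degree at most $d$. It commutes with the rotation $R$, since $\av{\kappa\otimes\kappa}$ is $R$-invariant. By averaging, we can thus choose an equivariant preimage $G$ of $h_0$ that depends linearly on $h_0$. The field $\eta_0=\nabla^\perp(\kappa\cdot G)$ is equivariant and divergence-free, has zero mean, and satisfies $-2\av{\kappa\cdot\eta_0}=h_0$. Set
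\[
S_0=\lambda_0-\partial_s\curl\eta_0 .
\]
This is a real invariant polynomial of degree at most $d$, with $\av{S_0}=\lambda_0$.

\smallskip
\emph{Step 2: decomposition into squares.} Write $S_0=\sum_{l=0}^dA_l(z,s)\bar z^l$, where $A_l$ is holomorphic in $z$. The invariance of $S_0$ gives $A_l\circ\sigma=R^{-l}A_l$, which is also the transformation rule of $z^l$. As $S_0$ is real,
\begin{equation}\label{squares}
S_0=\frac14\sum_{l=0}^d\bigl(|A_l+z^l|^2-|A_l-z^l|^2\bigr)=:\sum_{j=1}^{2d+2}\varsigma_j|C_j|^2,\qquad\varsigma_j=\pm1 .
\end{equation}
Each $C_j$ is a polynomial, holomorphic in $z$, that depends affinely on $(h_0,\lambda_0)$. Composition with $\sigma$ multiplies it by a fixed $q$-th root of unity.

\smallskip
\emph{Step 3: the oscillating displacement.} For a large integer $N$, let $N_j=\varsigma_j\,jqN+r_j$. We choose $r_j\in\{0,\dots,q-1\}$ so that composition with $\sigma$ multiplies $e^{\ii N_js}C_j$ by $R^2$. Define
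\[
f_0=I_z\sum_j\frac{e^{\ii N_js}}{\sqrt{2|N_j|}}\,C_j,\qquad f=f_0-\av{f_0}-\bar\kappa\,\frac{\av{\kappa f_0}}{\av{|\kappa|^2}},\qquad \xi=\bar f,\qquad g=\partial_zf .
\]
Then $f\circ\sigma=Rf$, so $\xi$ is equivariant. Since $\av\kappa=0$, we have $\av f=\av{\kappa f}=0$. Together with~\eqref{dz} and $\kappa\cdot\xi=\RE(\kappa f)$, this proves~\eqref{order1}. From $dz\wedge d\bar z=-2\ii\,dy_1\wedge dy_2$ we obtain
\[
\det D_y\xi=-|g|^2,\qquad S=2\IM(\bar g\,\partial_sg).
\]

The degrees in $y$ of these polynomials do not depend on $N$. The estimates that follow refer to their coefficients for real $s$, and are uniform on $\cK$. Integration by parts shows that $\av{f_0}$ and $\av{\kappa f_0}$ are $O(N^{-2})$. Hence $|g|^2=O(N^{-1})$ and
\[
S=\sum_j\varsigma_j|C_j|^2+\IM\sum_{j\ne l}\frac{\ii N_j}{\sqrt{|N_jN_l|}}\,e^{\ii(N_j-N_l)s}C_j\overline{C_l}+O(N^{-1}).
\]
The amplitudes in the second sum are bounded in $C^1$, and $|N_j-N_l|\ge N-1$ for $j\neq l$. Using~\eqref{squares} and integrating by parts again, we conclude that
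\begin{equation}\label{weak}
\av S-\lambda_0=O(N^{-1}),\qquad\partial_s^{-1}(S_0-S)=O(N^{-1}).
\end{equation}

\smallskip
\emph{Step 4: the second-order displacement.} Set
\[
\eta=\eta_0+\tfrac12I_z\Bigl(|g|^2-\av{|g|^2}+\ii\,\partial_s^{-1}(S_0-S)\Bigr).
\]
The function in parentheses is invariant and has zero mean, so $\eta$ is equivariant and has zero mean. By~\eqref{dz},
\[
\Div\eta=|g|^2-\av{|g|^2},\qquad\partial_s\curl\eta=(\lambda_0-S_0)+\widetilde{S_0}-\widetilde S=-\widetilde S .
\]
This is~\eqref{order2}. Moreover, $\eta-\eta_0=O(N^{-1})$ by~\eqref{weak}, so~\eqref{target} holds once $N$ is large. For this fixed $N$, the fields $\xi$ and $\eta$ depend polynomially on the coefficients of $(h_0,\lambda_0)$.
\end{proof}

\begin{proposition}\label{P.family}
Let $\cK$, $k$ and $\nu$ be as in Lemma~\ref{L.control}, and let $c\in\{0,1\}$. For every small enough $\delta>0$ and $\eps=\delta^3$, there is a solution $u\in\mathcal X$ of $\cF(u,\eps)=0$, depending continuously on $(h_0,\lambda_0)\in\cK$, such that
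\begin{equation}\label{family}
\norm u_{\mathcal X}\le C\delta,\qquad\norm{\delta^{-2}w-h_0}_{C^k(D_3)}+\norm{\delta^{-2}\Lambda-\lambda_0}_{C^k(D_3)}\le\nu .
\end{equation}
The constant $C$ is independent of $\delta$ and of $(h_0,\lambda_0)$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{L.control} with $\nu/2$ in place of $\nu$. Take $U=\partial_s(\delta\xi+\delta^2\eta)$, so that $X=y+\delta\xi+\delta^2\eta$. We first evaluate $\cF$ at $\eps=0$.

By~\eqref{order1} and~\eqref{order2}, $\partial_s\det D_yX=O(\delta^3)$. The coefficient of $dy_1\wedge dy_2$ in the closed form $E=\sum_idU_i\wedge dX_i$ is
\[
\delta\,\partial_s\curl\xi+\delta^2(\partial_s\curl\eta+S)+O(\delta^3)=\delta^2\av S+O(\delta^3).
\]
Consequently, for $j=1,2$, the coefficient of $\delta^j$ in $\widetilde E$ is a closed polynomial two-form with no $dy_1\wedge dy_2$ component. It can be written as $-d\varpi_j\wedge ds$ for a unique polynomial $\varpi_j$ vanishing at $y=0$. By uniqueness, $\varpi_j$ is invariant and has zero mean. Put
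\[
\varpi=\delta\varpi_1+\delta^2\bigl(\varpi_2+2c\av{\kappa\cdot\eta}-\av{|\partial_s\xi|^2}\bigr),\qquad u_\delta=(U,\varpi).
\]
At $\eps=0$ we have $d\theta=d\varpi\wedge ds+E$ and $w=-2\delta^2\av{\kappa\cdot\eta}$. Hence all three components of $\cF(u_\delta,0)$ are $O(\delta^3)$ in $\mathcal Y$. As $\cF$ is analytic, also $\cF(u_\delta,\delta^3)=O(\delta^3)$.

Corollary~\ref{C.correct} now gives an exact solution $u=u_\delta+O(\delta^3)$. For this solution,
\[
w=-2\delta^2\av{\kappa\cdot\eta}+O(\delta^3),\qquad\Lambda=\delta^2\av S+O(\delta^3)\qquad\text{in }\cA^0,
\]
uniformly on $\cK$. The result follows from~\eqref{target} and Lemma~\ref{L.algebra}.
\end{proof}

\section{Proof of the main theorem}\label{S.proof}

Extend $h$ and $\lambda$ to smooth $R$-invariant functions on $\R^2$, taking $\lambda=0$ if it is not prescribed. Critical points of finite multiplicity are isolated, so the critical set $Z$ of $h$ in $D$ is finite. Choose $r_0\in(1,2)$ so that $h$ has no other critical points in $D_{r_0}$, and an exponent $\mu$ that is valid at all points of $Z$. We need the following equivariant version of a classical lemma of Tougeron~\cite{Tougeron}.

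\begin{lemma}\label{L.conj}
Let $k\ge1$ and $k'=k+2\mu+3$. Suppose that $e$ is smooth and $R$-invariant, vanishes to order $2\mu$ on $Z$, and is small in $C^{k'}(D_2)$. Then there is an embedding $\chi:D\to D_2$ that commutes with $R$ and satisfies
\[
(h+e)\circ\chi=h,\qquad\norm{\chi-\Id}_{C^{k+1}(D)}\le C\norm e_{C^{k'}(D_2)} .
\]
\end{lemma}

\begin{proof}
Near a point of $Z$, Taylor's formula expresses $e$ in terms of the monomials of degree $2\mu$. Each of these is a product of two elements of the ideal $(\partial_1h,\partial_2h)$. Away from $Z$, we write $e=(e/|\nabla h|^2)|\nabla h|^2$. A partition of unity then gives, on $D_{r_0}$,
\[
e=\sum_{i,j}e_{ij}\,\partial_ih\,\partial_jh,\qquad\norm{e_{ij}}_{C^{k+3}}\le C\norm e_{C^{k'}} .
\]
Differentiating, we find $e=\mathbf a\cdot\nabla h$ and $\nabla e=\mathsf M\nabla h$, where the vector $\mathbf a$ and the matrix $\mathsf M$ are bounded in $C^{k+2}$ by $C\norm e_{C^{k'}}$. For $0\le t\le1$, the field $Y_t=-(\Id+t\mathsf M)^{-\top}\mathbf a$ satisfies
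\[
Y_t\cdot\nabla(h+te)=-e .
\]
This identity is preserved when $Y_t$ is averaged over the powers of $R$. The flow $\chi_t$ of the averaged field is defined on $D$ up to time one, and $(h+te)\circ\chi_t$ does not depend on $t$. Take $\chi=\chi_1$.
\end{proof}

The next lemma gives the minimizing property.

\begin{lemma}\label{L.energy}
Let $D_*\subset D_2$ be a smooth $R$-invariant closed topological disk, and let $B$ be one of the fields given by Propositions~\ref{P.equiv} and~\ref{P.family}. If $\delta$ is small enough, independently of $D_*$ and of the point of $\cK$, then~\eqref{energy} holds on $\overline\Omega=\Xi(D_*\times\T)$.
\end{lemma}

\begin{proof}
We lift $B$, the metric and $\Psi$ to the cover $D_*\times\T$. This multiplies all the integrals by $q$, and the lift of $\Psi$ can be chosen isotopic to the identity. Let $Q=B'-B$. Since
\[
\int|B'|^2-\int|B|^2=\int|Q|^2+2\int B^\flat(Q),
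\]
it suffices to show that $\int B^\flat(Q)\ge-\frac14\int|Q|^2$.

Introduce the angle $t=s+\eps\tau/T$. By~\eqref{period}, it satisfies $dt(B)=1/T$. From~\eqref{metric} and~\eqref{family} we obtain the following bounds, where the norms of the one-forms are Euclidean and $C$ is independent of $\delta$:
\begin{equation}\label{bounds}
|dy|\le C/\eps,\qquad|dt|\le C,\qquad\tfrac12\le T\le2,\qquad|\Lambda|\le C\delta^2 .
\end{equation}
Formula~\eqref{current} reads $dB^\flat=\eps^2\Lambda\,dy_1\wedge dy_2+c\,\eps\,T\,dt\wedge dT$. Hence
\begin{equation}\label{clebsch}
B^\flat=\beta_0+\eps^2\vartheta-\tfrac12c\,\eps\,T^2dt,
\end{equation}
where $\beta_0$ is closed and $\vartheta$ is a one-form on $D_2$ with $d\vartheta=\Lambda\,dy_1\wedge dy_2$.

Let $T'=T\circ\Psi^{-1}$. For any closed one-form $\beta$ and any smooth function $F$,
\begin{equation}\label{casimir}
\int F(T')\,\beta(B')=\int F(T)\,(\Psi^*\beta)(B)=\int F(T)\,\beta(B).
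\end{equation}
The second equality holds because $\Psi^*\beta-\beta$ is exact, while $F(T)B$ is divergence-free and tangent to the boundary. In particular, $\int\beta_0(Q)=0$.

For the last term of~\eqref{clebsch}, we use~\eqref{casimir} with $F(T)=T^2$ and $\beta=dt$. Since $dt(B')=1/T+dt(Q)$ and $\int(T'-T)=0$, we get
\begin{align*}
-\int T^2dt(Q)&=\int(T'^2-T^2)\,dt(B')\\
&=\int\frac{(T'-T)^2}T+\int(T'-T)(T'+T)\,dt(Q)\ \ge\ -C\int|Q|^2 .
\end{align*}

It remains to estimate $\int\vartheta(Q)=\int\vartheta(B')$. Let $\omega=\iota_BdV$, which is a positive two-form on $D_*$ by~\eqref{flux}. Let $\Gamma_y$ be the projection to $D_*$ of the closed curve $\Psi(\{y\}\times\T)$, and let $L_y$ be its length. Changing variables by $\Psi$ and integrating along the magnetic lines,
\[
\int\vartheta(B')=\int_{D_*}\Bigl(\oint_{\Gamma_y}\vartheta\Bigr)\,\omega .
\]
The cone over $\Gamma_y$ with vertex at one of its points lies in $D_2$ and has area at most $L_y^2/4$, counted with multiplicity. By Stokes' theorem, $|\oint_{\Gamma_y}\vartheta|\le\frac14L_y^2\sup|\Lambda|$. The curve $\Gamma_y$ is traced in time $2\pi T(y)$ with velocity $dy(B')=dy(Q)$. Thus the Cauchy--Schwarz inequality and~\eqref{bounds} give
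\[
\int_{D_*}L_y^2\,\omega\le4\pi\int|dy(Q)|^2\le\frac C{\eps^2}\int|Q|^2 .
\]
Collecting the three terms of~\eqref{clebsch}, we arrive at $\int B^\flat(Q)\ge-C(\delta^2+\eps)\int|Q|^2$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T.main} and~\ref{T.current}]
Take $c=1$, fix $k\ge1$, and let $k'$ be as in Lemma~\ref{L.conj}. For a smooth $R$-invariant function $f$, let $\mathsf j(f)$ be the collection of its jets of order $2\mu-1$ at the points of $Z$. These collections form a finite-dimensional space $\mathcal J$. We equip it with a norm such that $|\mathsf j(f)|\le\norm f_{C^{k'}(D_2)}$. Hermite interpolation, followed by averaging over the powers of $R$, gives a linear map $v\mapsto p_v$ from $\mathcal J$ to the invariant polynomials with $\mathsf j(p_v)=v$.

Let $\nu>0$ be small, and choose invariant polynomials $h_1$ and $\lambda_1$ within $\nu$ of $h$ and $\lambda$ in $C^{k'}(D_2)$. Apply Proposition~\ref{P.family}, with $k'$ derivatives, to the compact set
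\[
\cK=\{(h_1+p_v,\lambda_1):|v|\le2\nu\}.
\]
Write $\hat h_v=\delta^{-2}w$ for the solution with parameter $v$. The continuous map
\[
v\longmapsto v-\mathsf j(\hat h_v-h)=-\mathsf j(\hat h_v-h_1-p_v)-\mathsf j(h_1-h)
\]
sends the ball $|v|\le2\nu$ into itself. By Brouwer's theorem it has a fixed point. For this value of $v$, the function $e=\hat h_v-h$ vanishes to order $2\mu$ on $Z$. Moreover, $\norm e_{C^{k'}(D_2)}\le C\nu$, where $C$ does not depend on $\nu$ or $\delta$. Lemma~\ref{L.conj} then provides an embedding $\chi$ with $w\circ\chi=\delta^2h$.

Define $\Phi(y,s)=\Xi(\chi(y),s)$. This map descends to $M$ because $\chi$ commutes with $R$. As $X(\chi(y),s)$ is $C^1$-close to $y$, linear interpolation shows that $\Phi$ is an embedding isotopic to the tubular coordinates, and hence to $\Phi_0$.

Let $(B,P)$ be given by Proposition~\ref{P.equiv}. By Lemma~\ref{L.algebra}, both $B$ and $P$ are analytic near $\overline\Omega=\Phi(M)$. The field does not vanish and its lines are the images of the fibers, so it is tangent to $\partial\Omega$. We have $P\circ\Phi=\eps^2\delta^2h$. Multiplying $B$ by $(\eps\delta)^{-1}$ and $P$ by $(\eps\delta)^{-2}$, we obtain~(i). Statement~(ii) is Lemma~\ref{L.energy} with $D_*=\chi(D)$. As $\delta\to0$, the set $\overline\Omega$ converges in the Hausdorff distance to the image of $\gamma$, which has no symmetries. This gives~(iii).

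Finally, consider the current before the last rescaling. By~\eqref{current} and~\eqref{family}, the contraction of $\delta^{-2}\Xi^*(\curl B)$ with $H\det D_yX\,dy_1\wedge dy_2\wedge ds$ is
\[
\lambda\,dy_1\wedge dy_2+ds\wedge dh+O(\nu)\qquad\text{in }C^k(D_2\times\T),
\]
provided that $\delta$ is small. The leading term is the contraction of $\lambda\,\partial_s+\nabla^\perp h$ with $dy_1\wedge dy_2\wedge ds$. Since $H\det D_yX\to1$ as $\delta\to0$ and $\chi-\Id=O(\nu)$ in $C^{k+1}$, Theorem~\ref{T.current} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.class}]
Assume~(ii). We may suppose that the action is effective and identify $V$ with a model $M$. Then $h$ becomes an admissible function with nondegenerate critical points. Theorem~\ref{T.main} and the isotopy extension theorem give~(i).

Conversely, Epstein~\cite{Epstein} proved that a smooth flow on a compact orientable three-manifold, possibly with boundary, all of whose orbits are circles, has the same orbits as a smooth circle action. We apply this to the flow of $B$. The resulting action has no fixed points, and it preserves the pressure because $B\cdot\nabla P=0$.
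\end{proof}

\section{Force-free equilibria with prescribed factor}\label{S.ff}

For most functions $f$, the equations $\curl B=fB$ and $\Div B=0$ have no nonzero solutions, even locally~\cite{EP}. The same construction shows that this obstruction disappears for every admissible function once we allow a change of coordinates.

\begin{theorem}\label{T.ff}
Let $\Phi_0$ and $h$ be as in Theorem~\ref{T.main}. There are an embedding $\Phi$ isotopic to $\Phi_0$, a nowhere vanishing field $B$ and a function $f$, both analytic near $\overline\Omega=\Phi(M)$, such that
\[
\curl B=fB,\qquad\Div B=0,\qquad f\circ\Phi=h .
\]
The lines of $B$ are the images of the fibers, and statements \textup{(ii)} and \textup{(iii)} of Theorem~\ref{T.main} hold.
\end{theorem}

\begin{proof}
Take $c=0$. By~\eqref{flux} and~\eqref{current}, the field of Proposition~\ref{P.equiv} satisfies $\curl B=fB$ with $f\circ\Xi=\Lambda/\rho$. Here $\rho=1+O(\delta)$ in every $C^k$ norm.

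Repeat the proof of Theorem~\ref{T.main} with
\[
\cK=\{(0,h_1+p_v):|v|\le2\nu\},\qquad\hat h_v=\delta^{-2}\Lambda/\rho .
\]
If Proposition~\ref{P.family} is applied with tolerance $\nu/2$ and $\delta$ is small, then $\hat h_v$ is within $\nu$ of $h_1+p_v$, so the fixed-point argument is unchanged. We obtain an embedding with $f\circ\Phi=\delta^2h$, and Lemma~\ref{L.energy} applies as before. Dilating $\R^3$ by the factor $\delta^2$ divides $f$ by $\delta^2$ and preserves all the other conclusions.
\end{proof}

\end{document}
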